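\documentclass[a4paper,10pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{conv}[subsubsection]{Conventions}
\newtheorem{con}[subsubsection]{Construction}
\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{subsection}
\setdefaultenum{\normalfont (a)}{i.}{A.}{1.}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\gG}{\mathcal G}
\newcommand{\sS}{\mathcal S}
\newcommand{\oO}{\mathcal O}
\newcommand{\wW}{\mathcal W}
\newcommand{\rR}{\mathcal R}
\newcommand{\hH}{\mathcal H}
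\newcommand{\dD}{\mathcal D}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\DV}{\Diff^r_\mu(M)}
\newcommand{\DL}{\Diff^{r-1,1}(M)}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{The Centralizer of a Volume-Preserving Diffeomorphism of Finite Smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed connected manifold of dimension at least three with a volume form $\mu$, and let $r\ge2$ be an integer. We prove that the diffeomorphisms which commute only with their own powers are dense in $\DV$. This settles the volume-preserving version of Smale's twelfth problem in finite smoothness. The centralizer of a generic $f\in\DV$ is shown to consist of uniform limits of powers of $f$. It is trivial if $f$ has a periodic point, and it is trivial for generic $f$ whenever $\chi(M)\neq0$.
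\end{abstract}

\tableofcontents

\section*{Introduction and Statement of Results}
\addcontentsline{toc}{section}{Introduction and Statement of Results}

Every diffeomorphism $f$ commutes with the cyclic group $\langle f\rangle$ of its powers. If it commutes with no other diffeomorphism, its centralizer is called \emph{trivial}. The twelfth problem on Smale's list \cite{Sma98} asks whether each diffeomorphism of a compact manifold can be $C^r$-approximated by diffeomorphisms with trivial centralizer. A stronger form of the question asks whether these form a residual set (see \cite[Question 1]{BCW09}). Kopell \cite{Kop70} answered both questions on the circle for $r\ge2$. Palis and Yoccoz \cite{PY89} and Burslem \cite{Bur04} treated classes of hyperbolic and partially hyperbolic systems. For $r=1$, Bonatti, Crovisier and Wilkinson \cite{BCW09} proved that trivial centralizer is generic on every closed connected manifold.

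The group $\DV$ of $C^r$-diffeomorphisms preserving a volume form $\mu$ is nowhere dense in $\Diff^r(M)$, so Smale's question is a separate problem for this group. For $r=1$ it was solved in \cite{BCW08}, which is the result closest to ours. The proof there belongs to $C^1$-generic dynamics, where closing and connecting lemmas are available. For $r\ge2$ and $\dim M\ge3$, the results on $\DV$ that we know of require some hyperbolicity; see Rocha and Varandas \cite{RV18} for Anosov systems, and Damjanovi\'c, Wilkinson and Xu \cite{DWX21} and Barthelm\'e and Gogolev \cite{BG21} for partially hyperbolic systems. The present paper needs no hypothesis on the dynamics.

Let $M$ be a closed connected manifold of dimension $d\ge3$, let $\mu$ be a smooth volume form, and let $r\ge2$ be an integer. Denote by $\DL$ the group of $C^{r-1}$-diffeomorphisms whose derivatives of order $r-1$ are Lipschitz. It contains $\Diff^r(M)$. We take centralizers in this larger group:
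\[
 Z(f):=\{g\in\DL\mid gf=fg\}.
\]
In particular, the symmetries $g$ need not preserve $\mu$. Our main result is the following (Theorem \ref{thm:dense}).

\paragraph{Theorem A} \emph{There is a dense subset of $\DV$ all of whose elements $f$ satisfy $Z(f)=\langle f\rangle$. Moreover, for these $f$, if $g\in\DL$ and $gf^pg^{-1}=f^q$ for integers $p\ne0$ and $q$, then $p=q$ and $g\in\langle f\rangle$.}

\bigskip
For generic diffeomorphisms we determine the centralizer on every manifold (Theorem \ref{thm:closure}). The answer is a smooth counterpart of King's weak closure theorem in ergodic theory \cite{Kin86}.

\paragraph{Theorem B} \emph{There is a residual set $\rR\subseteq\DV$ such that, for $f\in\rR$, the group $Z(f)$ consists exactly of those elements of $\DL$ which are uniform limits of powers of $f$. In particular, $Z(f)$ is abelian.}

\bigskip
Call $f$ \emph{uniformly rigid} if $f^{n_j}\to\id$ uniformly for some sequence $n_j\to\infty$. By Theorem B, uniform rigidity is the only possible source of extra symmetries of a generic diffeomorphism. This leads to the next result (Corollary \ref{cor:generic}).

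\paragraph{Theorem C} \emph{Each $f\in\rR$ has trivial centralizer, unless it is uniformly rigid and has no periodic point. If $\chi(M)\ne0$, the diffeomorphisms with trivial centralizer form a residual subset of $\DV$.}

\bigskip
Several kinds of symmetries can be excluded generically without any condition on $M$ (Theorem \ref{thm:roots}).

\paragraph{Theorem D} \emph{A generic $f\in\DV$ has no proper root in $\DL$, commutes with no non-trivial element of finite order in $\DL$, and preserves no non-zero $C^r$ vector field. No two distinct powers of $f$ are conjugate in $\DL$.}

\bigskip
Thus the density question is answered for all $M$ and all finite $r\ge 2$. We do not obtain the full residual statement when $\chi(M)=0$, and the method does not apply to $r=\infty$. By Theorem C, the residual statement would follow from a positive answer to the next question.

\medskip\noindent
\textbf{Open Problem:} Suppose that $\chi(M)=0$. Is the set of uniformly rigid diffeomorphisms meager in $\DV$?

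\medskip
We describe the idea of the proof. Near a finite piece of the orbit of a point $x$, we perturb $f$ by volume-preserving plane waves of wavelength $\ve$ and amplitude comparable to $\ve^r$. As $\ve\to0$, they remain visible only in the $r$-th derivative. A symmetry which moves $x$ away from this piece of orbit has to reproduce the accumulated wave by its own $r$-th derivatives at the two ends of the piece. Preservation of volume makes this expensive. If $Df^n$ becomes large in both time directions, the frequency of a suitable wave is large at both ends. If it stays bounded for a long time, many small waves add up.

Some features of the argument come from earlier work. The division into a local step, which singles out orbits, and a global step goes back to \cite{Kop70,PY89}. Spreading a perturbation along an orbit is Pugh's idea from the closing lemma \cite{Pug67}. Passing to Lipschitz symmetries in order to gain compactness is taken from \cite{BCW09}, where it is credited to Navas. That the highest derivative enters the chain rule linearly is basic to Mather's work on commutators \cite{Mat74}. The constraint on oscillations in Lemma \ref{lem:weak} is of the kind used in compensated compactness \cite{Tar79}.

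Section \ref{sec:prelim} fixes notation and introduces compact sets of symmetries. Section \ref{sec:osc} contains the analytic and linear-algebraic tools, and the perturbations are constructed in Section \ref{sec:pert}. Theorems A--C are proved in Section \ref{sec:main}, and Theorem D is derived in Section \ref{sec:appl}.

\section{Preliminaries and Notation}\label{sec:prelim}

\begin{conv}
The data $M$, $\mu$, $d\ge3$ and $r\ge2$ are fixed throughout, and $\NN=\{1,2,\dots\}$. Vectors carry the Euclidean norm. Covectors are written as row vectors. For a multilinear map on $\RR^d$ with real or complex vector values, $|\cdot|$ is the supremum of its norm over real unit vectors. For a vector $w$ and a covector $\xi$ we write $w\otimes\xi^{r}$ for the map $(v_1,\dots,v_r)\mapsto(\xi v_1)\cdots(\xi v_r)\,w$. Its norm is $|w||\xi|^r$.
\end{conv}

\subsection{Charts and norms}

Regard $M$ as a submanifold of some $\RR^\nu$, with the induced Riemannian distance $\dist$. The metric
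\[
 d_0(f,g):=\max_{x\in M}\dist(f(x),g(x))
\]
is right invariant and makes $\Homeo(M)$ a topological group.

Fix a finite atlas of charts $\kappa\colon U_\kappa\to\RR^d$ which take $\mu$ to the standard volume form and extend to charts on neighborhoods of $\overline{U_\kappa}$. Such charts are obtained from arbitrary oriented ones by replacing the first coordinate with a primitive of the density of $\mu$. From now on, all charts belong to this atlas. For $u\in C^r(M,\RR^\nu)$ put
\[
 \norm{u}_r:=\max_\kappa\ \max_{0\le k\le r}\ \sup|D^k(u\circ\kappa^{-1})|.
\]
This norm induces the $C^r$-topology on $\DV\subseteq C^r(M,\RR^\nu)$, and $\DV$ is a Baire space.

\begin{rem}[The highest order chain rule]
Let $u=u_s\circ\dots\circ u_1$ be a composition of maps of class $C^{r-1,1}$ between open subsets of Euclidean spaces, where $u_1,\dots,u_{s-1}$ are local diffeomorphisms. Write $u=v_l\circ u_l\circ p_l$, with $p_l=u_{l-1}\circ\dots\circ u_1$ and $v_l=u_s\circ\dots\circ u_{l+1}$. Since $r\ge2$, almost everywhere
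\begin{equation}\label{eq:chain}
 D^ru=\sum_{l=1}^s (Dv_l\circ u_l\circ p_l)\,(D^ru_l\circ p_l)[Dp_l,\dots,Dp_l]+\Pi .
\end{equation}
Here $\Pi$ is a universal polynomial in the terms $D^ku_l\circ p_l$ with $1\le k\le r-1$.
\end{rem}

\begin{lem}\label{lem:norms}\mbox{}
\begin{compactenum}
\item For $f_0\in\DV$ there are $\rho,C>0$ such that each $f\in C^r(M,M)$ with $\norm{f-f_0}_r\le\rho$ is a diffeomorphism and satisfies
\[
 \norm{\vp f-f}_r\le C\norm{\vp-\id}_r\qquad\text{for all }\vp\in\Diff^r(M).
\]
\item There is a constant $\Lambda\geq 1$ with the following property. Let $\vp_n\in\Diff^r(M)$ be supported in a fixed compact subset of some $U_\kappa$, and suppose that $\hat\vp_n:=\kappa\vp_n\kappa^{-1}\to\id$ in $C^{r-1}$. Then
\[
 \norm{\vp_n-\id}_r\le\Lambda\sup|D^r\hat\vp_n|+o(1).
\]
\item If $\vp_1,\dots,\vp_s\in\Diff^r(M)$ have disjoint supports, then $\norm{\vp_s\cdots\vp_1-\id}_r=\max_l\norm{\vp_l-\id}_r$.
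\end{compactenum}
\end{lem}

\begin{proof}
(a) Diffeomorphisms form an open subset of $C^r(M,M)$. We have $\vp f-f=(\vp-\id)\circ f$, and the linear operators $u\mapsto u\circ f$ are uniformly bounded for $f$ near $f_0$.

(b) Let $\kappa'$ be any chart and put $\sigma=\kappa\circ\kappa'^{-1}$. Compare the derivatives of $\kappa^{-1}\circ\hat\vp_n\circ\sigma$ and $\kappa^{-1}\circ\id\circ\,\sigma$. Up to order $r-1$ their difference tends to zero uniformly. By \eqref{eq:chain}, in order $r$ it equals $D\kappa^{-1}\,D^r\hat\vp_n[D\sigma,\dots,D\sigma]+o(1)$. The factors $D\kappa^{-1}$ and $D\sigma$ are bounded in terms of the atlas.

(c) In this case $\vp_s\cdots\vp_1-\id=\sum_l(\vp_l-\id)$, and the summands have disjoint supports.
\end{proof}

We use the conservative Kupka--Smale theorem in the following form.

\begin{thm}[Robinson \cite{Rob70}]\label{thm:KS}
For $\dim M\ge3$, the set $\hH$ of those $f\in\DV$ all of whose periodic points are hyperbolic is residual in $\DV$.
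\end{thm}

If $f\in\hH$ and $k\ne0$, then $f^k$ has only finitely many fixed points. In particular, $f$ has infinite order.

\subsection{Compact sets of symmetries}

\begin{defn}\label{def:S}
Let $K\in\NN$. Denote by $\gG_K$ the set of all $g\in\DL$ such that every local representative $\kappa'\circ g^{\pm1}\circ\kappa^{-1}$ has its derivatives of orders $1,\dots,r$ bounded by $K$ (almost everywhere, in the case of order $r$). Put $P:=K!$ and, for $f\in\Homeo(M)$,
\[
 \sS_K(f):=\{g\in\gG_K\mid gf^P=f^Qg\text{ for some }Q\in\ZZ\text{ with }|Q|\le KP\}.
\]
\end{defn}

\begin{lem}\label{lem:compact}\mbox{}
\begin{compactenum}
\item The set $\gG_K$ is compact in $\Homeo(M)$, and its elements have a common Lipschitz constant. If $g_n\to g$ in $\gG_K$, the local representatives of $g_n^{\pm1}$ converge to those of $g^{\pm1}$ in $C^{r-1}$ on compact sets.
\item If $g\in\DL$ and $gf^pg^{-1}=f^q$ with $p\ne0$, then $g\in\sS_K(f)$ for all large $K$.
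\item If $f_n\to f$ in $\Homeo(M)$ and $g_n\in\sS_K(f_n)$, then along a subsequence the exponent $Q$ is constant and $g_n$ converges to some $g\in\gG_K$ with $gf^P=f^Qg$.
\item For each open set $\mathcal V\subseteq\Homeo(M)^2$, the set of all $f$ with $\{f\}\times\sS_K(f)\subseteq\mathcal V$ is open in $\Homeo(M)$.
\end{compactenum}
\end{lem}

\begin{proof}
(a) The bound on first derivatives gives a common Lipschitz constant for $g$ and $g^{-1}$. By the Arzel\`a--Ascoli theorem, each sequence in $\gG_K$ has a subsequence $(g_n)$ converging to a homeomorphism $g$. Consider a ball which is relatively compact in the domain of a local representative of $g^{\pm1}$. For large $n$ the corresponding representatives of $g_n^{\pm1}$ are defined on this ball, and their derivatives up to order $r-1$ are $K$-Lipschitz there. Hence they converge in $C^{r-1}$, and the bounds pass to the limit.

(b) Since the charts extend beyond the closures of their domains, $g\in\gG_K$ for all large $K$. If moreover $K\ge|p|,|q|$, raise the relation to the power $P/p$.

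Part (c) follows from (a), because there are only finitely many values of $Q$. Part (d) follows from (c).
\end{proof}

\section{Oscillations of the Highest Derivative}\label{sec:osc}

\subsection{Volume-preserving plane waves}

\begin{con}\label{con:wave}
Let $\xi$ be a unit covector, $w$ a unit vector with $\xi w=0$, and $\zeta\in C_c^\infty(\RR^d,[0,1])$. Let $e$ be the transpose of $\xi$, and choose $h\in\{\pm\sin,\pm\cos\}$ with $h^{(r+1)}=\cos$. For $0<\ve\le1$ define
\[
 \Phi_\ve(y):=\ve^{r+1}\zeta(y)\,h(\xi y/\ve),\qquad
 X_\ve:=(\partial_e\Phi_\ve)\,w-(\partial_w\Phi_\ve)\,e .
\]
The vector field $X_\ve$ is divergence free. Its flow $\theta_\ve^t$ consists of smooth volume-preserving diffeomorphisms supported in $\supp\zeta$.
\end{con}

\begin{lem}\label{lem:wave}
Fix $t\geq0$. As $\ve\to0$, we have $\theta^t_\ve\to\id$ in $C^{r-1}$ and, uniformly in $y$,
\begin{equation}\label{eq:wave}
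 D^r\theta_\ve^t(y)=t\,\zeta(y)\cos(\xi y/\ve)\;w\otimes\xi^r+o(1).
\end{equation}
Let $\psi$ be a $C^r$-diffeomorphism from a neighborhood of $\supp\zeta$ onto an open subset of $\RR^d$. Then $\psi\theta_\ve^t\psi^{-1}\to\id$ in $C^{r-1}$, and
\begin{equation}\label{eq:cost}
 \sup|D^r(\psi\theta^t_\ve\psi^{-1})|\le t\max_{y\in\supp\zeta}|D\psi(y)w|\,|\xi D\psi(y)^{-1}|^r+o(1).
\end{equation}
\end{lem}

\begin{proof}
Since $\xi w=0$ and $\xi e=1$,
\[
 X_\ve=\ve^r\zeta\,h'(\xi y/\ve)\,w+\ve^{r+1}h(\xi y/\ve)\bigl((\partial_e\zeta)w-(\partial_w\zeta)e\bigr).
\]
Thus $D^kX_\ve=O(\ve^{r-k})$ for $0\le k\le r+1$, and $D^rX_\ve=\zeta\cos(\xi y/\ve)\,w\otimes\xi^r+O(\ve)$.

Let $s\in[0,t]$. The fields $X_\ve$ are bounded in $C^r$, so the variational equations bound the derivatives of $\theta^s_\ve$ up to order $r$ uniformly. From $\partial_sD^k\theta_\ve^s=D^k(X_\ve\circ\theta^s_\ve)$ we obtain $\theta^s_\ve-\id=O(\ve^r)$ and $D^k(\theta^s_\ve-\id)=O(\ve)$ for $1\le k\le r-1$. For $k=r$, every term of $D^r(X_\ve\circ\theta^s_\ve)$ but one contains a derivative of $X_\ve$ of order at most $r-1$. Hence
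\[
 \partial_sD^r\theta^s_\ve=(D^rX_\ve\circ\theta_\ve^s)[D\theta_\ve^s,\dots,D\theta^s_\ve]+O(\ve)
 =D^rX_\ve+O(\ve^{-1}\ve^{r})+O(\ve).
\]
As $r\ge2$, integration gives \eqref{eq:wave}.

The convergence $\psi\theta_\ve^t\psi^{-1}\to\id$ in $C^{r-1}$ is now clear. Apply \eqref{eq:chain} to this composition. The derivatives of $\psi$ up to order $r$ are uniformly continuous on $\supp\zeta$. So the sum of the terms which do not contain $D^r\theta_\ve^t$ converges uniformly to the corresponding sum for $\psi\circ\id\circ\,\psi^{-1}$, which is $D^r\id=0$. The remaining term is estimated by \eqref{eq:wave}.
\end{proof}

\subsection{Weak limits}

The next lemma limits the oscillations which a map with bounded $r$-th derivative can carry.

\begin{lem}\label{lem:weak}
Let $V,V'\subseteq\RR^d$ be open, $\xi\ne0$ a covector and $\ve_n\to0$ positive numbers. Let $u_n,u\colon V\to V'$ be local $C^1$-diffeomorphisms with $u_n\to u$ in $C^1$ on compact sets. Let $G_n\colon V'\to\RR^d$ be maps of class $C^{r-1,1}$ which converge in $C^{r-1}$ on compact sets and satisfy $|D^rG_n|\le K$. Suppose that
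\[
 e^{-i\xi y/\ve_n}\,D^rG_n\circ u_n\longrightarrow\Theta\qquad\text{weak-$*$ in }L^\infty(V).
\]
Then for almost every $y\in V$ there is $b(y)\in\CC^d$ with
\[
 \Theta(y)=b(y)\otimes\bigl(\xi Du(y)^{-1}\bigr)^r\qquad\text{and}\qquad|b(y)|\,|\xi Du(y)^{-1}|^r\le K .
\]
\end{lem}

\begin{proof}
Almost everywhere, $\Theta(y)$ is a symmetric $r$-linear map of norm at most $K$, since these conditions survive weak-$*$ limits. The functions $E_n:=D^{r-1}G_n\circ u_n$ are locally Lipschitz and converge uniformly on compact sets. For $v\in\ker\xi$ and $\phi\in C_c^\infty(V)$, integration by parts gives
\begin{align*}
 \int\phi\,e^{-i\xi y/\ve_n}(D^rG_n\circ u_n)[Du_nv,\cdot,\dots,\cdot]\,dy
 &=\int\phi\,e^{-i\xi y/\ve_n}\,\partial_vE_n\,dy\\
 &=-\int(\partial_v\phi)\,e^{-i\xi y/\ve_n}E_n\,dy .
\end{align*}
The last integral tends to zero by the Riemann--Lebesgue lemma. Therefore $\Theta[Du\,v,\cdot,\dots,\cdot]=0$ almost everywhere. Let $v$ run through a basis of $\ker\xi$. By symmetry, $\Theta(y)$ vanishes as soon as one of its arguments lies in $Du(y)\ker\xi=\ker(\xi Du(y)^{-1})$. This proves the formula for $\Theta$. The inequality restates $|\Theta(y)|\le K$.
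\end{proof}

\subsection{Sequences of unimodular matrices}

By \eqref{eq:cost}, a linear map $A$ changes the $C^r$-size of a wave by the factor $|Aw||\xi A^{-1}|^r$. We choose waves which are cheap to produce along an orbit segment, but whose sum is expensive at both ends. It is essential that the length of the segment does not depend on the matrices.

\begin{lem}\label{lem:matrices}
For each $R\ge1$ there is $T\in\NN$ with the following property. Let $A_m\in\mathrm{SL}_d(\RR)$ for $|m|\le T$, with $A_0=I$. Then there are integers $-T\le\alpha<0<\beta\le T$, a unit covector $\xi$, a unit vector $w$ with $\xi w=0$, and numbers $t_m\ge0$ for $\alpha<m<\beta$, such that the norms
\[
 \omega_m(v):=|A_mv|\,|\xi A_m^{-1}|^r\qquad(v\in\CC^d)
\]
satisfy:
\begin{compactenum}
\item $t_m\,\omega_m(w)\le1$ for $\alpha<m<\beta$;
\item if $\omega_\alpha(v)\le1$ and $\omega_\beta(v')\le1$, then $R\,|v+v'|<\sum_mt_m$.
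\end{compactenum}
\end{lem}

\begin{proof}
Put $L:=2^{r+2}R$ and choose $T\ge L^{d+r}+1$. Let $\lambda_m:=|A_m^{-1}|$. The singular values of $A_m$ have product $1$, so $\lambda_m\ge1$ and $|A_m|\le\lambda_m^{d-1}$.

We first choose $\xi$ and $w$ for an arbitrary pair $\alpha,\beta$. For $l\in\{\alpha,\beta\}$ take unit vectors $p_l,q_l$ with $A_l^{-1}p_l=\lambda_lq_l$. After a change of sign, $\langle q_\alpha,q_\beta\rangle\ge0$. Let $\xi$ be the transpose of $(q_\alpha+q_\beta)/|q_\alpha+q_\beta|$. Then $\xi q_l\ge1/2$, whence $|\xi A_l^{-1}|\ge\lambda_l/2$. Consequently, for $l\in\{\alpha,\beta\}$,
\begin{equation}\label{eq:ends}
 \omega_l(v)\le1\quad\Longrightarrow\quad|v|\le\lambda_l|A_lv|\le2^r\lambda_l^{1-r}\le2^r/\lambda_l .
\end{equation}
Let $w$ be any unit vector in $\ker\xi$. It remains to choose $\alpha$, $\beta$ and the $t_m$.

\paragraph{Case 1:} \emph{There are $-T<\alpha<0<\beta<T$ with $\lambda_\alpha,\lambda_\beta\ge L$.} Put $t_0=1$ and $t_m=0$ for $m\ne0$. Then (a) holds because $\omega_0(w)=1$. In (b), the estimate \eqref{eq:ends} gives $R|v+v'|\le2^{r+1}R/L=1/2<t_0$.

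\paragraph{Case 2:} \emph{Otherwise.} Then $\lambda_m<L$ for all $m$ in a set $J$ which is either $\{1,\dots,T-1\}$ or $\{1-T,\dots,-1\}$. Take $\alpha=-T$ and $\beta=T$. Put $t_m=L^{1-d-r}$ for $m\in J$, and $t_m=0$ otherwise. For $m\in J$ we have $\omega_m(w)\le L^{d-1+r}$, which proves (a). In (b), the estimate \eqref{eq:ends} gives
\[
 R|v+v'|\le2^{r+1}R=L/2<(T-1)L^{1-d-r}=\sum_mt_m .\qedhere
\]
\end{proof}

\section{Perturbations which Constrain the Symmetries}\label{sec:pert}

\subsection{A single orbit segment}

\begin{prop}\label{prop:local}
For $K\in\NN$ and $a>0$ there is an integer $N=N(K,a)\ge K$ with the following property. Let $f\in\DV$, let $x\in M$ be such that the points $f^k(x)$, $|k|\le N$, are pairwise distinct, and let $W$ be an open set containing these points. Then there are diffeomorphisms $\vp\in\DV$, arbitrarily close to $\id$ with respect to $d_0$, such that
\[
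 \supp\vp\subseteq W,\qquad\norm{\vp-\id}_r\le a,\qquad g(x)\in W\ \text{ for all }g\in\sS_K(\vp f).
\]
\end{prop}

\begin{proof}
Recall that $P=K!$. Put $c:=a/(3\Lambda)$, with $\Lambda$ as in Lemma \ref{lem:norms}. Let $T$ be given by Lemma \ref{lem:matrices} for $R:=\max\{1,2K^{r+1}/c\}$, and set $N:=(K+1)PT$.

\paragraph{Step 1: The perturbation.} For $|m|\le T$ choose a chart $\kappa_m$ around $x_m:=f^{Pm}(x)$. We identify a neighborhood of $x$ with an open subset of $\RR^d$ by means of $\kappa_0$. Let $\psi_m:=\kappa_m\circ f^{Pm}$ near $x$, and put $A_m(y):=D\psi_m(y)\in\mathrm{SL}_d(\RR)$. Apply Lemma \ref{lem:matrices} to the matrices $A_m(x)$ to obtain $\alpha,\beta,\xi,w$ and the numbers $t_m$. Write
\[
 \omega_m^y(v):=|A_m(y)v|\,|\xi A_m(y)^{-1}|^r .
\]
Choose a closed ball $B$ around $x$ which is so small that
\begin{compactitem}
\item all $\psi_m$ are defined on a neighborhood of $B$,
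\item the sets $f^k(B)$, $|k|\le N$, are pairwise disjoint and contained in $W$,
\item $t_m\,\omega_m^y(w)\le2$ for $y\in B$ and $\alpha<m<\beta$.
\end{compactitem}
Take a smooth function $\zeta$ with values in $[0,1]$ which is supported in the interior of $B$ and equals $1$ near $x$. Let $\theta_n^t$ be the flow of Construction \ref{con:wave} for $\ve_n=1/n$. Define
\[
 \vp_n:=f^{Pm}\circ\theta_n^{ct_m}\circ f^{-Pm}\quad\text{on }f^{Pm}(B),\qquad\alpha<m<\beta,
\]
and $\vp_n:=\id$ outside the compact set $\Sigma:=\bigcup_{\alpha<m<\beta}f^{Pm}(B)\subseteq W$. Then $\vp_n\in\DV$ and $d_0(\vp_n,\id)\to0$. By \eqref{eq:cost} and Lemma \ref{lem:norms}\,(b),\,(c),
\[
 \norm{\vp_n-\id}_r\le2\Lambda c+o(1)\le a\qquad\text{for large }n.
\]

Put $f_n:=\vp_nf$ and $\tau:=c\sum_mt_m$. Follow a point of $f^{P\alpha}(B)$ through the disjoint sets $f^k(B)$ under $f_n$. It passes through each wave exactly once, so
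\begin{equation}\label{eq:tower}
 f_n^{P(\beta-\alpha)}\circ f^{P\alpha}=f^{P\beta}\circ\theta_n^\tau\qquad\text{on }B.
\end{equation}

We claim that $\vp_n$ has the last required property for all large $n$. Assume the contrary. After passing to a subsequence, there are $g_n\in\sS_K(f_n)$ with $g_n(x)\notin W$. By Lemma \ref{lem:compact}\,(c), we may assume that $g_nf_n^P=f_n^Qg_n$ for a fixed $Q$, and that $g_n\to g\in\gG_K$. Then $gf^P=f^Qg$ and $g(x)\notin W$.

\paragraph{Step 2: A factorization of the wave.} The points $f^k(g(x))$ with $|k|\le KPT$ do not lie in $\Sigma$. Indeed, otherwise $g(x)\in f^{Pm-k}(B)$ with $|Pm-k|\le N$, and this set is contained in $W$. In particular, the $f$-orbit segment from $g(x_\alpha)=f^{Q\alpha}(g(x))$ to $g(x_\beta)=f^{Q\beta}(g(x))$ avoids $\Sigma$. Hence $f_n^{Q(\beta-\alpha)}=f^{Q(\beta-\alpha)}$ on a neighborhood of $g(x_\alpha)$ which does not depend on $n$. Combine this with \eqref{eq:tower} and the relation $g_nf_n^{P(\beta-\alpha)}=f_n^{Q(\beta-\alpha)}g_n$. We find an open ball $V$ around $x$, on which $\zeta=1$, such that for large $n$
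\[
 \theta_n^\tau=f^{-P\beta}\circ g_n^{-1}\circ f^{Q(\beta-\alpha)}\circ g_n\circ f^{P\alpha}\qquad\text{on }V.
\]
Choose charts around $g(x_\alpha)$ and $g(x_\beta)$, and shrink $V$. In charts the identity reads
\begin{equation}\label{eq:factor}
 \theta_n^\tau=\psi_\beta^{-1}\circ H_n\circ F\circ G_n\circ\psi_\alpha\qquad\text{on }V.
\end{equation}
Here $G_n$ represents $g_n$ near $x_\alpha$, the map $H_n$ represents $g_n^{-1}$ near $g(x_\beta)$, and $F$ represents $f^{Q(\beta-\alpha)}$. The maps $\psi_\alpha$, $F$ and $\psi_\beta^{-1}$ are of class $C^r$ and independent of $n$. By Lemma \ref{lem:compact}\,(a), we may assume that $G_n\to G$ and $H_n\to H$ in $C^{r-1}$ on the domains involved. In the limit,
\begin{equation}\label{eq:limit}
 \id=\psi_\beta^{-1}\circ H\circ F\circ G\circ\psi_\alpha .
\end{equation}
Since $g\in\gG_K$, we have $|(DG)^{-1}|\le K$ and $|(DH)^{-1}|\le K$.

\paragraph{Step 3: Comparison of the oscillations.} Put $u_n:=F\circ G_n\circ\psi_\alpha$. By \eqref{eq:limit}, $u_n\to u:=H^{-1}\circ\psi_\beta$ in $C^1$. Apply \eqref{eq:chain} to \eqref{eq:factor}. Almost everywhere on $V$,
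\begin{equation}\label{eq:top}
 D^r\theta_n^\tau=Y_n\,(D^rG_n\circ\psi_\alpha)[A_\alpha,\dots,A_\alpha]
 +Y_n'\,(D^rH_n\circ u_n)[Du_n,\dots,Du_n]+C_n .
\end{equation}
The matrices $Y_n$ and $Y_n'$ are the derivatives of $\psi_\beta^{-1}\circ H_n\circ F$ and of $\psi_\beta^{-1}$ at the appropriate points. By \eqref{eq:limit}, they converge uniformly:
\[
 Y_n\to A_\alpha^{-1}(DG\circ\psi_\alpha)^{-1},\qquad Y_n'\to A_\beta^{-1}.
\]
The remainder $C_n$ involves derivatives of $G_n$ and $H_n$ only up to order $r-1$, and derivatives of the three fixed maps up to order $r$. Hence $C_n$ converges uniformly as well.

Multiply \eqref{eq:top} by $e^{-i\xi y/\ve_n}$. Pass to a subsequence along which $e^{-i\xi y/\ve_n}D^rG_n\circ\psi_\alpha$ and $e^{-i\xi y/\ve_n}D^rH_n\circ u_n$ converge weak-$*$ in $L^\infty(V)$. By Lemma \ref{lem:weak}, their limits are $b\otimes(\xi A_\alpha^{-1})^r$ and $b'\otimes(\xi (Du)^{-1})^r$, where
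\[
 |b|\,|\xi A_\alpha^{-1}|^r\le K,\qquad|b'|\,|\xi (Du)^{-1}|^r\le K .
\]
The term containing $C_n$ tends to zero weak-$*$ by the Riemann--Lebesgue lemma. By \eqref{eq:wave}, the left hand side tends to $\frac\tau2\,w\otimes\xi^r$. Thus, for almost every $y\in V$,
\[
 \tfrac{\tau}{2}\,w=v(y)+v'(y),\qquad\text{where }v:=A_\alpha^{-1}(DG\circ\psi_\alpha)^{-1}b\ \text{ and }\ v':=A_\beta^{-1}b'.
\]
From $H\circ u=\psi_\beta$ we get $\xi A_\beta^{-1}=\xi(Du)^{-1}(DH\circ u)^{-1}$, so $|\xi A_\beta^{-1}|\le K|\xi(Du)^{-1}|$. Therefore
\[
 \omega_\alpha^y(v(y))\le K^2\le K^{r+1},\qquad\omega_\beta^y(v'(y))\le K^{r+1}.
\]

Let $y$ tend to $x$ through points at which these relations hold. The vectors $v(y)$ and $v'(y)$ stay bounded, so we may pass to limits along a sequence. After division by $K^{r+1}$ we obtain $v_0,v_0'\in\CC^d$ with $\omega^x_\alpha(v_0)\le1$, $\omega^x_\beta(v_0')\le1$ and
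\[
 R\,|v_0+v_0'|=\frac{Rc}{2K^{r+1}}\sum_mt_m\ge\sum_mt_m .
\]
This contradicts Lemma \ref{lem:matrices}\,(b).
\end{proof}

\subsection{From orbit segments to the whole manifold}

The number $N(K,a)$ depends neither on $f$ nor on $x$. Perturbations with disjoint supports do not add up in norm. We may therefore treat arbitrarily many points with the same $a$ and the same $N$.

\begin{defn}
For $K,N\in\NN$ and $\delta>0$, let $\oO(K,N,\delta)$ be the set of all $f\in\Homeo(M)$ with the following property: for each $g\in\sS_K(f)$ there is an integer $k$ with $|k|\le N$ and $d_0(g,f^k)<\delta$. By Lemma \ref{lem:compact}\,(d), this set is open in $\Homeo(M)$.
\end{defn}

\begin{prop}\label{prop:global}
Let $K\in\NN$, $a>0$ and $N=N(K,a)$. For each $f\in\hH$ and each $\delta>0$ there are diffeomorphisms $\vp\in\DV$, arbitrarily close to $\id$ with respect to $d_0$, such that
\[
 \norm{\vp-\id}_r\le a\qquad\text{and}\qquad\vp f\in\oO(K,N,\delta).
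\]
\end{prop}

\begin{proof}
Let $\ell\geq 1$ be a common Lipschitz constant for the elements of $\gG_K$ and the maps $f^k$, $|k|\le N$. The periodic points of $f$ of period at most $2N$ form a finite set. Remove from $M$ small open geodesic balls around these points, with disjoint closures and radii less than $\delta/(8\ell)$. The remaining set $M_0$ is compact and connected, it is the closure of its interior, and every point of $M$ lies within $\delta/(8\ell)$ of it. The number
\[
 \gamma:=\min\{\dist(f^k(x),f^l(x))\mid x\in M_0,\ -N\le k<l\le N\}
\]
is positive. Choose $\eta>0$ such that $\eta':=(2\ell+1)\eta<\min\{\gamma/2,\delta/4\}$.

Take an $\eta$-dense subset $\{z_1,\dots,z_s\}$ of $M_0$ whose points lie on pairwise distinct $f$-orbits. This is possible because orbits are countable. Choose pairwise disjoint open neighborhoods $W_j$ of the segments $\{f^k(z_j)\mid |k|\le N\}$, each contained in the $\eta$-neighborhood of its segment. By Lemma \ref{lem:compact}\,(d), the sets
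\[
 \mathcal P_j:=\{f'\in\Homeo(M)\mid g(z_j)\in W_j\text{ for all }g\in\sS_K(f')\}
\]
are open.

We construct $\vp_1,\dots,\vp_s\in\DV$ with $\supp\vp_j\subseteq W_j$, $\norm{\vp_j-\id}_r\le a$ and
\[
 \vp_j\cdots\vp_1f\in\mathcal P_1\cap\dots\cap\mathcal P_j .
\]
Suppose that $\vp_1,\dots,\vp_{j-1}$ have been chosen. They fix $W_j$ pointwise, so $z_j$ has the same orbit segment under $\vp_{j-1}\cdots\vp_1f$ as under $f$. Apply Proposition \ref{prop:local} to this map, $z_j$ and $W_j$. Taking $\vp_j$ close enough to $\id$ with respect to $d_0$, we remain in the open set $\mathcal P_1\cap\dots\cap\mathcal P_{j-1}$. This completes the induction.

Put $\vp:=\vp_s\cdots\vp_1$. Then $\norm{\vp-\id}_r\le a$ by Lemma \ref{lem:norms}\,(c). We can make $d_0(\vp,\id)$ as small as we wish. In particular, we may assume that $d_0((\vp f)^k,f^k)<\delta/2$ for $|k|\le N$.

Let $g\in\sS_K(\vp f)$. For each $j$ there is $k_j$ with $|k_j|\le N$ and $\dist(g(z_j),f^{k_j}(z_j))<\eta$. Hence the closed sets
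\[
 \{x\in M_0\mid\dist(g(x),f^k(x))\le\eta'\},\qquad|k|\le N,
\]
cover $M_0$. They are pairwise disjoint because $2\eta'<\gamma$. As $M_0$ is connected, one of them is all of $M_0$. For the corresponding $k$ we obtain $d_0(g,f^k)\le\eta'+2\ell\cdot\delta/(8\ell)<\delta/2$, and so $d_0(g,(\vp f)^k)<\delta$.
\end{proof}

\section{Centralizers of Dense and Generic Diffeomorphisms}\label{sec:main}

\subsection{Density of trivial centralizers}

We apply Proposition \ref{prop:global} infinitely often. The $C^r$-sizes of all perturbations, and hence all the numbers $N$, are fixed in advance. The accuracy $\delta$ at one stage can then be adapted to the number $N$ of the following stage. This forces the approximating powers to become stationary.

\begin{thm}\label{thm:dense}
Let $\dD$ be the set of all $f\in\DV$ with the following property: if $g\in\DL$ and $gf^pg^{-1}=f^q$ with $p\ne0$, then $p=q$ and $g\in\langle f\rangle$. Then $\dD$ is dense in $\DV$.
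\end{thm}

\begin{proof}
Let $f_0\in\DV$. Take $\rho$ and $C$ as in Lemma \ref{lem:norms}\,(a), where $\rho$ may be chosen arbitrarily small. For $K\in\NN$ put
\[
 a_K:=2^{-K-1}\rho/C,\qquad N_K:=N(K,a_K).
\]
For $\delta>0$ consider the open set
\[
 \mathcal A_K(\delta):=\{f'\in\Homeo(M)\mid d_0(f'^{\,k},\id)>2\delta\text{ for }0<|k|\le N_K+N_{K+1}\}.
\]

\paragraph{Step 1: An inductive construction.} Set $\wW_0:=\Homeo(M)$ and $\delta_0:=1$. For $K\in\NN$ we construct $f_K\in\DV$, an open neighborhood $\wW_K$ of $f_K$ in $\Homeo(M)$, and a number $0<\delta_K\le\delta_{K-1}/2$, such that
\begin{gather}
 \norm{f_K-f_{K-1}}_r\le2^{-K}\rho,\label{eq:cauchy}\\
 \overline{\wW_K}\subseteq\wW_{K-1}\cap\mathcal A_K(\delta_K)\cap\oO(K,N_K,\delta_K).\label{eq:nested}
\end{gather}
Suppose that this has been done up to $K-1$. By Theorem \ref{thm:KS} there is $f'\in\hH\cap\wW_{K-1}$ with $\norm{f'-f_{K-1}}_r\le2^{-K-1}\rho$. Then $\norm{f'-f_0}_r<\rho$. Since $f'$ has infinite order, we can choose $0<\delta_K\le\delta_{K-1}/2$ with $f'\in\mathcal A_K(\delta_K)$.

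Proposition \ref{prop:global} yields $\vp$ with $\norm{\vp-\id}_r\le a_K$ and $f_K:=\vp f'\in\oO(K,N_K,\delta_K)$. We take $d_0(\vp,\id)$ so small that $f_K$ stays in $\wW_{K-1}\cap\mathcal A_K(\delta_K)$. By Lemma \ref{lem:norms}\,(a), $\norm{f_K-f'}_r\le Ca_K$, which gives \eqref{eq:cauchy}. The right hand side of \eqref{eq:nested} is an open set containing $f_K$, so a small ball around $f_K$ serves as $\wW_K$.

\paragraph{Step 2: The limit.} By \eqref{eq:cauchy}, the sequence $(f_K)$ converges in $C^r$ to a volume-preserving map $f$ with $\norm{f-f_0}_r\le\rho$. Hence $f\in\DV$. By \eqref{eq:nested}, $f$ lies in every $\overline{\wW_K}$, and so
\[
 f\in\mathcal A_K(\delta_K)\cap\oO(K,N_K,\delta_K)\qquad\text{for all }K\in\NN .
\]
As $N_K\ge K$, it follows that $f$ has infinite order.

Let $g\in\DL$ satisfy $gf^pg^{-1}=f^q$ with $p\ne0$. By Lemma \ref{lem:compact}\,(b), $g\in\sS_K(f)$ for all large $K$. For these $K$ there are integers $k_K$ with $|k_K|\le N_K$ and $d_0(g,f^{k_K})<\delta_K$. By right invariance,
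\[
 d_0(f^{k_K-k_{K+1}},\id)=d_0(f^{k_K},f^{k_{K+1}})<2\delta_K .
\]
Since $f\in\mathcal A_K(\delta_K)$, we must have $k_K=k_{K+1}$. Thus $k_K$ is eventually equal to some $k$, and $\delta_K\to0$ implies $g=f^k$. Then $f^p=f^q$, so $p=q$. This shows that $f\in\dD$.
\end{proof}

\subsection{The generic centralizer}

\begin{thm}\label{thm:closure}
The set
\[
 \rR:=\hH\cap\bigcap_{K,l\in\NN}\ \bigcup_{N\in\NN}\oO(K,N,1/l)
\]
is residual in $\DV$. For $f\in\rR$ we have
\[
 Z(f)=\DL\cap\overline{\langle f\rangle},
\]
where the closure is taken in $\Homeo(M)$. In particular, $Z(f)$ is abelian. Moreover, $f^p$ and $f^q$ are not conjugate in $\DL$ for $p\ne q$.
\end{thm}

\begin{proof}
Each set $\DV\cap\bigcup_N\oO(K,N,1/l)$ is open in $\DV$. It is dense by Theorem \ref{thm:KS}, Lemma \ref{lem:norms}\,(a) and Proposition \ref{prop:global}, in which $a$ may be taken arbitrarily small. Hence $\rR$ is residual.

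Let $f\in\rR$, and let $g\in\DL$ satisfy $gf^pg^{-1}=f^q$ with $p\ne0$. Then $g\in\sS_K(f)$ for some $K$, so for each $l$ the map $g$ is within $1/l$ of a power of $f$. Thus $g$ belongs to the abelian group $\overline{\langle f\rangle}$. Therefore $f^p=f^q$, and $p=q$ because $f$ has infinite order. This proves the last assertion. The case $p=q=1$ gives one inclusion in the formula for $Z(f)$, and the other is clear.
\end{proof}

\begin{cor}\label{cor:generic}
If $f\in\rR$ and $Z(f)\ne\langle f\rangle$, then $f$ is uniformly rigid, $f$ has no periodic point, and $\chi(M)=0$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:closure}, some $g\notin\langle f\rangle$ is the limit of a sequence $f^{k_j}$. Necessarily $|k_j|\to\infty$. Pass to a subsequence such that $n_j:=|k_{j+1}-k_j|\to\infty$. Then $d_0(f^{n_j},\id)=d_0(f^{k_{j+1}},f^{k_j})\to0$, so $f$ is uniformly rigid.

Suppose that $f$ has a periodic orbit $O$. It is hyperbolic, and it is not repelling because $f$ preserves volume. Its stable manifold therefore contains a point $z\notin O$. Then $\dist(f^{n_j}(z),O)\to0$, which contradicts $f^{n_j}(z)\to z$.

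Finally, for large $j$ the map $f^{n_j}$ is homotopic to the identity and has no fixed point. The Lefschetz fixed point theorem gives $\chi(M)=0$.
\end{proof}

\section{Application to Roots, Finite Symmetries and Flows}\label{sec:appl}
\setcounter{subsubsection}{0}

Some kinds of symmetries are described by countably many closed conditions. For these, the density statement of Theorem \ref{thm:dense} improves to a generic statement on every manifold. Together with the last assertion of Theorem \ref{thm:closure}, the following result proves Theorem D.

\begin{thm}\label{thm:roots}
For all $f$ in a residual subset of $\DV$, the following holds:
\begin{compactenum}
\item The group $Z(f)/\langle f\rangle$ is torsion free. In particular, $Z(f)$ is torsion free, and $f\ne g^m$ for all $g\in\DL$ and $m\ge2$.
\item The only $C^r$ vector field preserved by $f$ is zero.
\end{compactenum}
\end{thm}

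\begin{proof}
Elements of the dense set $\dD$ have infinite order, as one sees by taking $g=\id$ in the definition of $\dD$.

(a) For $K,m\in\NN$ and $l\in\ZZ\setminus m\ZZ$, consider the sets
\begin{align*}
 &\{f\in\DV\mid gf=fg\text{ and }g^m=f^l\text{ for some }g\in\gG_K\},\\
 &\{f\in\DV\mid gf=fg,\ g^m=\id\text{ and }d_0(g,\id)\ge1/K\text{ for some }g\in\gG_K\}.
\end{align*}
They are closed because $\gG_K$ is compact. They do not meet $\dD$, so they are nowhere dense. Let $f\in\hH$ lie in none of them, and let $g\in Z(f)$ satisfy $g^m=f^l$ for some $m\in\NN$ and $l\in\ZZ$. The first family of sets shows that $m$ divides $l$. The second family, applied to $gf^{-l/m}$, shows that $g=f^{l/m}$. The remaining assertions follow because $f$ has infinite order.

(b) Let $\mathcal E_K$ be the set of all $f\in\DV$ for which $\sS_K(f)$ contains a compact connected set of $d_0$-diameter at least $1/K$. A sequence of such subsets of the compact space $\gG_K$ has a subsequence which converges in the Hausdorff metric, and the limit is again compact, connected and of diameter at least $1/K$. By Lemma \ref{lem:compact}\,(c), the set $\mathcal E_K$ is therefore closed. It does not meet $\dD$, since $\sS_K(f)\subseteq\langle f\rangle$ is countable for $f\in\dD$. Hence $\bigcup_K\mathcal E_K$ is meager.

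Suppose that $f$ preserves a non-zero $C^r$ vector field with flow $(g_t)$. Then $\{g_t\mid0\le t\le1\}$ is compact, connected and of positive diameter. Its elements commute with $f$, and they and their inverses are bounded in $C^r$. Thus $f\in\mathcal E_K$ for large $K$.
\end{proof}

\begin{thebibliography}{BCW08}
\addcontentsline{toc}{section}{References}

\bibitem[BCW08]{BCW08} C.~Bonatti, S.~Crovisier and A.~Wilkinson, \emph{$C^1$-generic conservative diffeomorphisms have trivial centralizer}, J. Mod. Dyn. \textbf{2} (2008), 359--373. arXiv:0710.3989.

\bibitem[BCW09]{BCW09} C.~Bonatti, S.~Crovisier and A.~Wilkinson, \emph{The $C^1$ generic diffeomorphism has trivial centralizer}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{109} (2009), 185--244. arXiv:0804.1416.

\bibitem[BG21]{BG21} T.~Barthelm\'e and A.~Gogolev, \emph{Centralizers of partially hyperbolic diffeomorphisms in dimension 3}, Discrete Contin. Dyn. Syst. \textbf{41} (2021). arXiv:1911.05532.

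\bibitem[Bur04]{Bur04} L.~Burslem, \emph{Centralizers of partially hyperbolic diffeomorphisms}, Ergodic Theory Dynam. Systems \textbf{24} (2004), 55--87.

\bibitem[DWX21]{DWX21} D.~Damjanovi\'c, A.~Wilkinson and D.~Xu, \emph{Pathology and asymmetry: centralizer rigidity for partially hyperbolic diffeomorphisms}, Duke Math. J. \textbf{170} (2021). arXiv:1902.05201.

\bibitem[Kin86]{Kin86} J.~King, \emph{The commutant is the weak closure of the powers, for rank-1 transformations}, Ergodic Theory Dynam. Systems \textbf{6} (1986), 363--384.

\bibitem[Kop70]{Kop70} N.~Kopell, \emph{Commuting diffeomorphisms}, in: Global Analysis, Proc. Sympos. Pure Math. \textbf{14}, Amer. Math. Soc., 1970, 165--184.

\bibitem[Mat74]{Mat74} J.~N.~Mather, \emph{Commutators of diffeomorphisms}, Comment. Math. Helv. \textbf{49} (1974), 512--528.

\bibitem[Pug67]{Pug67} C.~C.~Pugh, \emph{The closing lemma}, Amer. J. Math. \textbf{89} (1967), 956--1009.

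\bibitem[PY89]{PY89} J.~Palis and J.-C.~Yoccoz, \emph{Rigidity of centralizers of diffeomorphisms}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 81--98.

\bibitem[Rob70]{Rob70} R.~C.~Robinson, \emph{Generic properties of conservative systems}, Amer. J. Math. \textbf{92} (1970), 562--603.

\bibitem[RV18]{RV18} J.~Rocha and P.~Varandas, \emph{The centralizer of $C^r$-generic diffeomorphisms at hyperbolic basic sets is trivial}, Proc. Amer. Math. Soc. \textbf{146} (2018), 247--260. arXiv:1606.00132.

\bibitem[Sma98]{Sma98} S.~Smale, \emph{Mathematical problems for the next century}, Math. Intelligencer \textbf{20} (1998), no.~2, 7--15.

\bibitem[Tar79]{Tar79} L.~Tartar, \emph{Compensated compactness and applications to partial differential equations}, in: Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV, Res. Notes in Math. \textbf{39}, Pitman, 1979, 136--212.

\end{thebibliography}
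\end{document}
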